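\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\mbC}{\mathbb C}
\newcommand{\mbP}{\mathbb P}
\newcommand{\mbR}{\mathbb R}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\bt}{\mathbf t}
\newcommand{\bq}{\mathbf q}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\KW}{\mathrm{KW}}
\newcommand{\ox}{\overline{x}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\numberwithin{equation}{section}

\begin{document}

\title{Virasoro constraints for real target curves}
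\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Virasoro constraints for the real Gromov--Witten invariants of every smooth connected real curve, in all genera and degrees and with arbitrary insertions, including odd ones. This answers a question of Georgieva and Zinger. For the projective line the constraints come from a Givental-type operator with a term linear in the genus parameter, of the kind used by Alexandrov, Basalaev, and Buryak to construct open descendant potentials. We pass to the other curves using degenerations and tautological relations. We then solve the constraints and obtain a closed formula for the full real descendant potential as a sum over self-conjugate partitions.
\end{abstract}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Virasoro constraints}

The \emph{Virasoro conjecture}~\cite{EHX97} predicts that the generating series of descendant Gromov--Witten invariants of a smooth projective variety is annihilated by a sequence of explicit differential operators. For varieties with semisimple quantum cohomology it follows from the work of Givental and Teleman~\cite{Giv01,Tel12}. Recent preprints treat complete intersections and projective bundles~\cite{OAI26a,OAI26b}.

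\medskip

Curves of positive genus are not semisimple. For them the conjecture was proved by Okounkov and Pandharipande~\cite{OP06b}. In this case the Virasoro operators remove the descendants of the unit, and a second family of operators removes the descendants of odd classes. The descendants of the point class, called \emph{stationary}, are computed by the Gromov--Witten/Hurwitz correspondence~\cite{OP06a}. Together, these results solve the Gromov--Witten theory of complex curves.

\medskip

\subsection{Real Gromov--Witten invariants of curves}

By a \emph{real curve} we mean a compact Riemann surface $X$ with an antiholomorphic involution $\phi$ such that $X/\phi$ is connected. Either $X$ is connected, or it is a \emph{doublet} $C\sqcup\overline C$, whose two \emph{halves} are exchanged by $\phi$. The components of the fixed locus $X^\phi$ are called \emph{ovals}.

\medskip

Let $X$ be connected of genus $h$, and let $\omega\in H^2(X)$ be the class of a point. Consider real stable maps to $X$ of degree $d$ from curves of arithmetic genus $g$ with $l$ pairs of conjugate marked points $(x_i,\ox_i)$. Georgieva and Zinger~\cite{GZ18} constructed a virtual fundamental class on their moduli space. Its real dimension is
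\begin{equation}\label{eq:dimension}
2\bigl(g-1+l+d(1-h)\bigr).
\end{equation}
The class depends on a \emph{real orientation} of $X$. We use the version of this notion, and the resulting orientations of the moduli spaces, from~\cite{GI21,GZ23a}. Every real curve admits a real orientation in this sense.

\medskip

For $v_i\in H^*(X)$, denote by $\langle\tau_{k_1}(v_1)\cdots\tau_{k_l}(v_l)\rangle^\bullet_d$ the integral of $\prod\psi_i^{k_i}\ev_i^*v_i$, where the domain may be disconnected and both classes are taken at $x_i$. The genus is determined by~\eqref{eq:dimension}. Exchanging~$x_i$ and~$\ox_i$ reverses the orientation and the sign of $\psi_i$. So an insertion $\tau_k(v)$ with $\phi^*v=(-1)^kv$ gives zero.

\medskip

Choose a basis $\gamma_\alpha$ of $H^1(X)$ consisting of eigenvectors of $\phi^*$. We attach
\begin{itemize}
\item an even variable $t_k$ to $\tau_k(1)$, for odd $k$;
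\item an even variable $u_k$ to $\tau_k(2\omega)$, for all $k\ge0$;
\item an odd variable $s^\alpha_k$ to $\tau_k(\gamma_\alpha)$, whenever $\phi^*\gamma_\alpha=(-1)^{k+1}\gamma_\alpha$.
\end{itemize}
If $w^I$ runs through these variables and $\tau_I$ is the corresponding insertion, the \emph{real descendant potential} of degree $d$ is
$$
Z^X_d(t,u,s):=\sum_{l\ge0}\frac{1}{2^l\,l!}\sum_{I_1,\ldots,I_l}w^{I_1}\cdots w^{I_l}\langle\tau_{I_1}\cdots\tau_{I_l}\rangle^\bullet_d.
$$
It contains all the real descendant invariants of degree $d$. It does not depend on the $u_k$ with odd $k$, but these variables will be needed for doublets.

\medskip

Georgieva and Ionel~\cite{GI21,GI22} proved a degeneration formula for real target curves and computed their local invariants, which have no descendant insertions. Guidoni~\cite{Gui}, as reported in~\cite{GZ23b}, showed that real invariants of $\mbP^1$ satisfy hierarchies of types CKP and KdV. Georgieva and Zinger pointed out in~\cite[Section~1]{GZ23b} that no analogue of the Virasoro conjecture was known for the real invariants of Riemann surfaces. We formulate and prove one.

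\medskip

\subsection{The main results}

Put
$$
\chi:=\chi(X/\phi)=1-h,\qquad(\gamma,\gamma'):=\frac12\int_X\gamma\gamma',\qquad q_l:=t_l-\delta_{l,1},\qquad H_n:=\sum_{r=1}^n\frac1r.
$$
For even $k\ge0$ define
\begin{align}
L_k:={}&\sum_{l\text{ odd}}\frac{(l+k)!}{(l-1)!}\,q_l\left(\frac{\p}{\p t_{l+k}}+\chi\,(H_{l+k}-H_{l-1})\frac{\p}{\p u_{l+k-1}}\right)+\sum_{l\ge0}\frac{(l+k+1)!}{l!}\,u_l\frac{\p}{\p u_{l+k}}\label{eq:L}\\
&+\sum_{l\ge0}\left(l+\frac{k+1}{2}\right)\frac{(l+k)!}{l!}\,s^\alpha_l\frac{\p}{\p s^\alpha_{l+k}}+\frac{\chi}{2}\sum_{\substack{a,b\ge0\\a+b=k-2}}(a+1)!\,(b+1)!\,\frac{\p^2}{\p u_a\p u_b}.\notag
\end{align}
These operators satisfy $[L_k,L_m]=(k-m)L_{k+m}$. For each variable $s^\alpha_n$ define
\begin{equation}\label{eq:D}
D_n(\gamma_\alpha):=\sum_{l\text{ odd}}\frac{(l+n-1)!}{(l-1)!}\,q_l\frac{\p}{\p s^\alpha_{l+n-1}}+\sum_{l\ge0}\frac{(l+n)!}{l!}\,(\gamma_\alpha,\gamma_\beta)\,s^\beta_l\frac{\p}{\p u_{l+n-1}}.
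\end{equation}
By linearity, $D_n(\gamma)$ is defined for all $\gamma$ with $\phi^*\gamma=(-1)^{n+1}\gamma$.

\medskip

\begin{theorem}\label{theorem:main}
For every connected real curve $X$, every real orientation, and every $d\ge0$, all the operators $L_k$ and $D_n(\gamma)$ annihilate $Z^X_d$.
\end{theorem}

\medskip

The constraints can be solved explicitly. For a partition $\lambda$ of $d$, let $\lambda'$ be the conjugate partition and $\dim\lambda$ the dimension of the corresponding representation of $S_d$. If $\lambda=\lambda'$ has $r$ boxes on the diagonal, put $\epsilon_\lambda:=(-1)^{(d-r)/2}$. Define a linear functional $\Tr_\lambda$ on $\mbC[y]$ by $\Tr_\lambda1:=0$ and
$$
\Tr_\lambda y^k:=\bp_k(\lambda):=\sum_{i\ge1}\left[\left(\lambda_i-i+\tfrac12\right)^k-\left(-i+\tfrac12\right)^k\right]+(1-2^{-k})\zeta(-k),\qquad k\ge1.
$$
Let $\varphi(y)$ be the compositional inverse of $Y(x):=x-\sum_{l\text{ odd}}t_l\frac{x^l}{l!}$, and put
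$$
U(x):=\sum_{l\ge0}u_l\frac{x^{l+1}}{(l+1)!},\qquad A(x):=\sum_{l\text{ odd}}H_lq_l\frac{x^l}{l!},\qquad B(x):=\frac12\sum_{k,l\ge0}(\gamma_\alpha,\gamma_\beta)s^\alpha_ks^\beta_l\frac{x^{k+l}}{k!\,l!}.
$$

\medskip

\begin{theorem}\label{theorem:formula}
For every connected real curve $X$ of genus $h$ with a real orientation there is a sign $\pm$ such that, for all $d\ge 0$,
$$
Z^X_d=(\pm1)^d\sum_{\lambda\vdash d,\ \lambda=\lambda'}\left(\epsilon_\lambda\frac{\dim\lambda}{d!}\right)^{1-h}\exp(G_\lambda),
$$
where
$$
G_\lambda:=\Tr_\lambda\left[U(\varphi)+B(\varphi)\varphi'-\chi\left(A(\varphi)+y+y\log\frac{\varphi}{y}\right)\right]+\frac\chi2\,\Tr_\lambda^{\otimes2}\log\frac{\varphi(y_1)-\varphi(y_2)}{y_1-y_2}.
$$
\end{theorem}

\medskip

\noindent The coefficient of each monomial in $t,u,s$ under the traces is a polynomial, so $G_\lambda$ is well defined. The theorem shows that, up to the sign, the invariants depend only on the ring $H^*(X)$ with its integral and its involution. In particular, they detect neither the number of ovals nor the periods of the odd insertions along the ovals. The case $t=s=0$ follows directly from~\cite{GI21,GI22,OP06a}, and we claim no novelty for it.

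\medskip

\subsection{The method}

Alexandrov, Basalaev, and Buryak~\cite{ABB22} construct open descendant potentials by adding to Givental's quadratic operators first order terms proportional to the genus parameter~$\eps$. They show that the enlarged group is transitive in genus $0$, and they prove the string and dilaton equations by moving operators through the action. We use this idea for the real projective line. Here the $\eps$-linear term glues a marked point to its conjugate, and the operator acts on a single Kontsevich--Witten tau-function. In physics, such a shift appears in~\cite{COY07}, and the doubling of the propagator that we meet appears in~\cite{Wal09}.

\medskip

We reach the other curves by degeneration, following the strategy of~\cite{OP06b}. There is a difficulty that has no complex counterpart. The degeneration formula applies only to classes that vanish on the pinched circles, and an odd class may have a nonzero period along an oval. We first treat one curve where this happens, the elliptic curve with one oval. We compare it with the elliptic curve without ovals by means of tautological relations, in the manner of~\cite{FSZ10}. We then use these two curves to remove the ovals of an arbitrary curve one at a time.

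\medskip

The change of variable in Theorem~\ref{theorem:formula} is suggested by the matrix model descriptions of the complex projective line~\cite{EY94,MN07}.

\medskip

\subsection{Notation and conventions}

\begin{itemize}
\item Homology and cohomology have complex coefficients. We write $\overline v:=\phi^*v$; this operation is $\mbC$-linear. The Poincar\'e pairing is $\eta$, and $\eta^{-1}$ is the class of the diagonal.

\smallskip

\item Repeated indices $\alpha,\beta$ are summed. Terms containing a variable that has not been introduced are omitted. Derivatives in odd variables act from the left, and the Koszul sign rule is understood.

\smallskip

\item The symbol $\doteq$ means equality up to a factor $(\pm1)^d$, where the sign depends only on the target curves and their real orientations.
\end{itemize}

\medskip

\section{Properties of real and complex invariants}\label{section:properties}

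In this section we state the facts about virtual classes, and about complex target curves, that we take from the literature.

\medskip

\subsection{Splitting of the domain}\label{subsection:domain}

Let $\cR_l$ be the moduli space of stable, possibly disconnected, curves with an antiholomorphic involution and $l$ pairs of conjugate marked points. Its components are compact orbifolds without boundary. We consider homology classes on $\cR_l$ component by component. The connected curves of genus $g$ form $\cR_{g,l}$, which has dimension $3g-3+2l$.

\medskip

Let $\sigma_i$ be the involution of $\cR_l$ exchanging $x_i$ and $\ox_i$. Let $\iota\colon\cR_{l+2}\to\cR_l$ glue $x_{l+1}$ to $x_{l+2}$ and~$\ox_{l+1}$ to $\ox_{l+2}$. The map $\iota$ identifies $\cR_{l+2}$ with the space of curves with a chosen branch at a nonreal node. Its normal bundle is a complex line bundle with Euler class $-\psi_{l+1}-\psi_{l+2}$.

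\medskip

Let $X$ be connected. Cap the virtual class with $\prod\ev_i^*v_i$, push it forward to $\cR_l$, and sum over the degrees with weights $Q^d$. This gives classes $\Theta_l(v_1,\ldots,v_l)\in H_*(\cR_l)[[Q]]$. They have the following properties~\cite{GZ19,GI21,GI22}; see~\cite{GZ23a,GZ23b} for a systematic account with our orientations.
\begin{enumerate}
\item[(A1)] $\Theta_l$ is $S_l$-equivariant, and $\sigma_{i*}\Theta_l(\ldots,v_i,\ldots)=-\Theta_l(\ldots,\overline v_i,\ldots)$.
\item[(A2)] $\Theta$ is multiplicative under disjoint union of curves.
\item[(A3)] $\iota^!\Theta_l(v)=\Theta_{l+2}(v,\eta^{-1})$.
\item[(A4)] On the space $\oM_{g,l}$ of doublets with a chosen half containing $x_1,\ldots,x_l$, we have $\Theta_l(v)=\Omega_{g,l}(v)\cap[\oM_{g,l}]$. Here $\Omega$ is the complex Gromov--Witten cohomological field theory (CohFT) of $X$, with Novikov variable $(-1)^{1-h}Q^2$.
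\end{enumerate}
The corresponding identities hold for the virtual classes on the spaces of maps, before the domain is stabilized. The invariants do not change under deformations of $(X,\phi)$.

\medskip

The invariants $\langle\ldots\rangle_{g,d}$ with connected domain vanish for $d=0$. Indeed, the moduli space is $\cR_{g,l}\times X^\phi$, and the obstruction bundle is pulled back from the first factor. So the insertions from~$X$ would have to be of total degree $1$, whereas~\eqref{eq:dimension} is even. The same holds if we insert any class of even degree from $\cR_{g,l}$. The dilaton and divisor equations~\cite{GZ23b} read
\begin{align}
\Bigl\langle\tau_1(1)\prod_{i=1}^l\tau_{k_i}(v_i)\Bigr\rangle_{g,d}&=2(g-1+l)\Bigl\langle\prod_{i=1}^l\tau_{k_i}(v_i)\Bigr\rangle_{g,d},\label{eq:dilaton}\\
\Bigl\langle\tau_0(\omega)\prod_{i=1}^l\tau_{k_i}(v_i)\Bigr\rangle_{g,d}&=d\,\Bigl\langle\prod_{i=1}^l\tau_{k_i}(v_i)\Bigr\rangle_{g,d}+2\sum_{i=1}^l\bigl\langle\cdots\tau_{k_i-1}(\omega v_i)\cdots\bigr\rangle_{g,d}.\label{eq:divisor}
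\end{align}

\medskip

\subsection{Boundary classes}

Let $j\colon\cR_{g,l}\to\oM_{g,2l}$ forget the involution. For $a\in H^*(\oM_{g,2l})$ put
$$
\langle a;v\rangle_{g,l}:=\int_{\cR_{g,l}}j^*a\cap\Theta_l(v).
$$
Let $\xi\colon\mathcal B\to\oM_{g,2l}$ be the gluing map of a boundary divisor. Let $\cR_{\mathcal B}\subset\cR_{l+2}$ consist of the curves that give a point of $\mathcal B$ when $\ox_{l+1}$ is glued to $\ox_{l+2}$, and let $j_{\mathcal B}\colon\cR_{\mathcal B}\to\mathcal B$ be the resulting map. Lemma~\ref{lemma:boundary} and (A3) give
\begin{equation}\label{eq:splitting}
\langle\xi_*b;v\rangle_{g,l}=\int_{\cR_{\mathcal B}}j_{\mathcal B}^*b\cap\Theta_{l+2}(v,\eta^{-1}).
\end{equation}
A curve in $\cR_{\mathcal B}$ is of one of the following types:
\begin{enumerate}[ (i)]
\item a connected curve of genus $g-2$;
\item a doublet;
\item two invariant connected curves of total genus $g-1$;
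\item a doublet with halves of genus $g'$, together with a connected curve of genus $g-2g'$.
\end{enumerate}
So all invariant connected components have genus less than $g$, except in type (iv) with $g'=0$. In that case the node cuts off a rational tail containing no conjugate pair of marked points, and the invariant component has fewer than $l$ marked pairs.

\medskip

\subsection{Degeneration of the target}

Let $X$ be a real curve with a pair of distinct points $p,\phi(p)$. For $\mu\vdash d$, the real invariants relative to this pair with ramification profile $\mu$ define a potential $Z^X[\mu](t,u,s)$ as before. If $X$ is a doublet, we take for $\omega$ the class of a point on the half $C$ containing~$p$. With $\mathrm{ch}_\lambda$ the irreducible characters of $S_d$, put
$$
Z^X_\lambda:=\sum_{\mu\vdash d}\mathrm{ch}_\lambda(\mu)Z^X[\mu].
$$

\medskip

Given two such curves $X_1,X_2$, glue $p_1$ to $p_2$ and $\phi(p_1)$ to $\phi(p_2)$, and smooth the two nodes. The result is a real curve $X=X_1\#X_2$ whose quotient is the connected sum of the two quotients. We call the vanishing cycles $c,\phi(c)$ the \emph{neck}. Real orientations of the two pairs glue to a real orientation of $X$, and every real orientation of $X$ arises in this way.

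\medskip

Let $W_c\subset H^1(X)$ be the subspace of classes vanishing on the neck. It is the first cohomology of the nodal curve, so there is an equivariant surjection
$$
W_c\to H^1(X_1)\oplus H^1(X_2),\qquad\gamma\mapsto(\gamma',\gamma'').
$$
We regard $s_k=s^\alpha_k\gamma_\alpha$ as a vector in $H^1(X)$. The following results are due to Georgieva and Ionel~\cite{GI21,GI22}.
\begin{enumerate}
\item[(B1)] If all $s_k$ lie in $W_c$, then for independent variables $u',u''$
\begin{equation}\label{eq:degeneration}
Z^X_d(t,u'+u'',s)=\sum_{\lambda\vdash d}Z^{X_1}_\lambda(t,u',s')\,Z^{X_2}_\lambda(t,u'',s'').
\end{equation}
\item[(B2)] For a doublet, $Z^X[\mu]$ equals, up to $(\pm1)^d$, the complex disconnected potential of $C$ relative to $p$ with insertions $t_k\tau_k(1)$, $u_k\tau_k(\omega)$, and $\tau_k(s_k|_C)$.
\item[(B3)] For $\mbP^1$ with either real structure, $Z^X_\lambda(0,0,0)\doteq\epsilon_\lambda$ if $\lambda=\lambda'$, and $Z^X_\lambda(0,0,0)=0$ otherwise.
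\end{enumerate}
In~\cite{GI21,GI22}, (B1) and (B2) are identities of virtual classes for maps without free marked points and without contracted connected components. Marked points are added by pulling back along the forgetful maps. Contracted invariant components contribute zero, as in Section~\ref{subsection:domain}, and contracted doublets obey the complex degeneration formula. We have used the orthogonality of characters to rewrite the sum over $\mu$ as a sum over $\lambda$. The variables $u'$ and $u''$ correspond to the two lifts of $\omega$ to the nodal curve.

\medskip

\subsection{Complex target curves}

Whenever the operators~\eqref{eq:L} and~\eqref{eq:D} act on a relative potential, we take $\chi:=\chi(X/\phi)-1$. For a doublet we also take $(\gamma_\alpha,\gamma_\beta):=\int_C\gamma_\alpha\gamma_\beta$. Put
$$
E_\lambda(u):=\exp\left(\sum_{k\ge0}u_k\frac{\bp_{k+1}(\lambda)}{(k+1)!}\right).
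$$
The $\bp_k$ separate partitions, and $\bp_k(\lambda')=(-1)^{k+1}\bp_k(\lambda)$. Hence the $E_\lambda$ are linearly independent, and $E_\lambda$ is independent of all $u_k$ with odd $k$ if and only if $\lambda=\lambda'$.

\medskip

By (B2), the theorems of Okounkov and Pandharipande give the following for a doublet $X$.
\begin{enumerate}
\item[(C1)] $Z^X_\lambda(0,u,0)\doteq(\dim\lambda/d!)^{\chi(C)-1}E_\lambda(u)$, by~\cite{OP06a}.
\item[(C2)] All the operators $L_k$ and $D_n(\gamma)$ annihilate $Z^X_\lambda$, by~\cite{OP06b}.
\end{enumerate}
Our operators are those of~\cite{OP06b} restricted to $t_0=t_2=\ldots=0$, with one change. In~\cite{OP06b} the coefficient of $s_l\frac{\p}{\p s_{l+k}}$ in $L_k$ is $(l+k+1)\frac{(l+k)!}{l!}$ on $H^{1,0}(C)$ and $l\frac{(l+k)!}{l!}$ on $H^{0,1}(C)$. The complex invariants are preserved by the monodromy group, and hence by its Zariski closure $\mathrm{Sp}(H^1(C))$. So the two coefficients may be exchanged. The operator~\eqref{eq:L} is the average of the two versions.

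\medskip

\section{A Givental-type formula for the real projective line}\label{section:line}

In this section $X=\mbP^1$, with either real structure and any real orientation. We express its potential through the Kontsevich--Witten tau-function and deduce Theorem~\ref{theorem:main} in this case.

\medskip

By~\eqref{eq:dimension} the degree is determined by the other data, so we may put $Q:=\sqrt{-1}$. Then the quantum product on $V:=H^*(\mbP^1)$ satisfies $\omega\star\omega=1$. The idempotents $e_\pm=\frac12(1\pm\omega)$ satisfy $\overline e_\pm=e_\mp$ and $\eta(e_\pm,e_\pm)=\pm\frac12$. We call a $V$-valued series $f(z)$ \emph{admissible} if $\overline f(-z)=-f(z)$. A \emph{real extension} is any collection of even-dimensional homology classes satisfying (A1)--(A4). Formula~\eqref{eq:splitting} holds for every real extension.

\medskip

\subsection{The complex theory}

Define $\mu\in\mathrm{End}(V)$ by $\mu(1)=-\frac12$ and $\mu(\omega)=\frac12\omega$. Let $R(z)=\mathrm{Id}+\sum_{k\ge1}R_kz^k$ be the unique solution of
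\begin{equation}\label{eq:R}
[R_{k+1},2\omega\star]=(k+\mu)R_k,\qquad k\ge0.
\end{equation}
By uniqueness, $\overline{R(z)v}=R(-z)\overline v$. Put
$$
T(z):=z\left(1-R^{-1}(z)1\right),\qquad\cV(z,w):=\frac{\eta^{-1}-\left(R^{-1}(z)\otimes R^{-1}(w)\right)\eta^{-1}}{z+w}.
$$
Then $T$ is admissible, and $\cV$ is symmetric with $\overline\cV(-z,-w)=\cV(z,w)$. Let $\Omega^{\mathrm{top}}$ be the degree $0$ part of $\Omega$. The Givental--Teleman theorem~\cite{Tel12,PPZ15} states that
\begin{equation}\label{eq:Teleman}
\Omega(v)=\sum_{k\ge0}\frac{1}{2^kk!}\,\xi^k_*\,\Omega^0\bigl(R^{-1}(\psi)v,\cV^{\otimes k}\bigr),\qquad\Omega^0(v):=\sum_{m\ge0}\frac{1}{m!}\,\pi^m_*\,\Omega^{\mathrm{top}}\bigl(v,T(\psi)^{\otimes m}\bigr).
\end{equation}
Here $\pi^m$ forgets $m$ points and $\xi^k$ glues $k$ pairs of points on a possibly disconnected curve. Each series is evaluated at the $\psi$-classes of the points where it is inserted.

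\medskip

We need two properties of the CohFT $\Omega^0$. First, on a connected curve it vanishes if both $e_+$ and $e_-$ are inserted. Second, complex conjugation on $\oM_{g,l}$ takes $\Omega^0_{g,l}(v)$ to $(-1)^{g-1}\Omega^0_{g,l}(\overline v)$. Both properties are clear for $\Omega^{\mathrm{top}}$. The second passes to $\Omega^0$ because conjugation changes the signs of $\psi$ and of $\pi_*$, and $T$ is admissible.

\medskip

\subsection{A family of real extensions}

Define $\Theta^0$ on disjoint unions of doublets by (A1), (A2), and (A4), with $\Omega^0$ in place of $\Omega$. On all other components put $\Theta^0:=0$. Conjugation multiplies $[\oM_{g,l}]$ by $(-1)^{g-1+l}$, so the second property of $\Omega^0$ shows that $\Theta^0$ does not depend on the choice of halves.

\medskip

Let $\theta\colon\cR_{l+1}\to\cR_l$ glue $x_{l+1}$ to $\ox_{l+1}$. For an admissible series $N\in V[[z]]$ define
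\begin{align}
\Theta^R_l(v)&:=\sum_{k\ge0}\frac{1}{4^kk!}\,\iota^k_*\,\Theta^0_{l+2k}\bigl(R^{-1}(\psi)v,\cV^{\otimes k}\bigr),\label{eq:ThetaR}\\
\Theta^N_l(v)&:=\sum_{m\ge0}\frac{1}{2^mm!}\,\theta^m_*\,\Theta^R_{l+m}\bigl(v,N(\psi)^{\otimes m}\bigr).\label{eq:ThetaN}
\end{align}
On each component of $\cR_l$ the sums are finite.

\medskip

\begin{lemma}\label{lemma:extension}
The collection $\Theta^N$ is a real extension.
\end{lemma}
\begin{proof}
We first check (A3) for $\Theta^0$. Both sides vanish unless the curve in $\cR_{l+2}$ is a union of doublets. Suppose that $x_{l+1}$ and $x_{l+2}$ lie on opposite halves of one doublet. Then gluing makes this doublet connected, so the left-hand side is zero. The right-hand side is a combination of the classes $\Omega^0(\ldots,e_\pm,e_\mp)$, which vanish. In all other cases (A3) is a gluing axiom of $\Omega^0$.

\medskip

For $\Theta^R$, property (A1) follows from $\overline{R(z)v}=R(-z)\overline v$, and (A2) follows from the exponential form of~\eqref{eq:ThetaR}. By the symmetries of $\cV$, each term is unchanged if we replace the chosen branch at one of the $k$ pairs of nodes by any of the three other branches. On a doublet, two of these four branches lie on the chosen half. So~\eqref{eq:ThetaR} reduces there to~\eqref{eq:Teleman}, which proves (A4).

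\medskip

To prove (A3) for $\Theta^R$, consider the fibre product of $\iota$ and $\iota^k$. The branch chosen by $\iota$ either lies at a new node, and then the intersection is transverse, or is one of the $4k$ branches already cut. By the excess intersection formula,
$$
\iota^!\iota^k_*\Theta^0(\ldots,\cV^{\otimes k})=\iota^k_*\Theta^0(\ldots,\eta^{-1},\cV^{\otimes k})-4k\,\iota^{k-1}_*\Theta^0\bigl(\ldots,(\psi_{l+1}+\psi_{l+2})\cV,\cV^{\otimes(k-1)}\bigr).
$$
After summation over $k$, the insertion at $x_{l+1},x_{l+2}$ becomes
$$
\eta^{-1}-(\psi_{l+1}+\psi_{l+2})\cV=\left(R^{-1}(\psi_{l+1})\otimes R^{-1}(\psi_{l+2})\right)\eta^{-1},
$$
which is (A3).

\medskip

Finally, $\theta$ creates a real node and $\iota$ creates nonreal ones. So these maps are transverse, and~$\iota^!$ commutes with $\theta_*$. The image of $\theta$ contains no doublets. Hence all four properties pass from $\Theta^R$ to $\Theta^N$.
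\end{proof}

\medskip

\subsection{Comparison with the geometric theory}

\begin{lemma}\label{lemma:comparison}
There is an admissible $N\in V[[z]]$ such that $\Theta$ and $\Theta^N$ give the same numbers $\langle a;v\rangle_{g,l}$ for all $l\ge1$.
\end{lemma}
\begin{proof}
Denote the difference of the two numbers by $\delta_{g,l}(a;v)$.

\medskip

We choose the coefficients of $N$ one at a time so that $\delta_{0,l}=0$ for all $l\ge2$. Suppose that $\delta_{0,l'}=0$ for $l'<l$. The classes of positive degree on $\oM_{0,2l}$ are spanned by boundary classes, so~$\delta_{0,l}$ vanishes on them by~\eqref{eq:splitting}. By (A1), the only remaining number is $\delta_{0,l}(1;\omega^{\otimes l})$. In genus $0$ the series $N$ enters~\eqref{eq:ThetaN} only through the term $m=1$, evaluated on a rational doublet. Therefore the coefficient $N_{l-2}$ does not affect $\delta_{0,l'}$ for $l'<l$, and it contributes $2^{l-1}\eta(\omega^{\star l},N_{l-2})$ to $\langle1;\omega^{\otimes l}\rangle_{0,l}$. Admissibility allows $N_{l-2}$ to be any multiple of $\omega^{\star(l-1)}$, and $\eta(\omega^{\star l},\omega^{\star(l-1)})=1$. So we can achieve $\delta_{0,l}=0$.

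\medskip

Suppose now that $\delta_{g,l}(a;v)\ne0$ for some $g\ge1$, $l\ge1$, and homogeneous $a$. We call $3g-3+2l-\deg a$ the \emph{codegree} of $a$; it is nonnegative. Choose an example with $g$ minimal, and then with minimal codegree $D$. We may assume that $v_1=e$ is one of the two idempotents.

\medskip

For $i>l$, let $P_i$ be the pull-back of $\Delta_{13}-\Delta_{23}\in H^2(\oM_{g,3})$ under the map that remembers $(x_1,\ox_1,x_i)$. Here $\Delta_J$ denotes the divisor of curves with a rational tail carrying exactly the points in $J$. We claim that
\begin{equation}\label{eq:step}
\delta_{g,n+1}(P_{n+1}\,\pi^*b;w,e)=\delta_{g,n}(b;w)
\end{equation}
whenever $b\in H^*(\oM_{g,2n})$ has codegree $D$ and $w_1=e$, where $\pi$ forgets the last pair.

\medskip

The class $P_{n+1}$ is a signed sum of the divisors $\Delta_J$ such that $J$ contains $x_{n+1}$ and exactly one of $x_1,\ox_1$. Apply~\eqref{eq:splitting} to each of them. If $J$ contains a conjugate pair, then $\cR_{\mathcal B}$ is empty. Otherwise $\cR_{\mathcal B}=\oM_{0,|J|+1}\times\cR_{g,n+2-|J|}$, with $\Omega$ on the first factor and $\delta$ on the second. The part of $\Omega$ of positive degree is paired with classes of codegree less than $D$ on the second factor, so it contributes nothing. We may thus replace $\Omega$ by $\Omega^{\mathrm{top}}$.

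\medskip

If $|J|\ge3$, the restriction of $\pi^*b$ is pulled back along the map forgetting $x_{n+1}$ on the first factor, and the integral vanishes. The term $J=\{\ox_1,x_{n+1}\}$ vanishes because $\overline e\star e=0$. The term $J=\{x_1,x_{n+1}\}$ gives $\delta_{g,n}(b;w)$ because $e\star e=e$. This proves~\eqref{eq:step}.

\medskip

The class $P_{n+1}\pi^*b$ again has codegree $D$. Iterating~\eqref{eq:step}, we get, for every $m$,
$$
\delta_{g,l}(a;v)=\delta_{g,l+m}\bigl(P_{l+1}\cdots P_{l+m}\,\pi^*a;v,e^{\otimes m}\bigr).
$$
By Lemma~\ref{lemma:nilpotence}, for large $m$ the class on the right is a sum of push-forwards from divisors lying over the boundary of $\oM_{g,2}$, where we remember $x_1$ and $\ox_1$. A divisor $\Delta_J$ lies over this boundary only if $J$ contains both $x_1$ and $\ox_1$. So in~\eqref{eq:splitting} all invariant connected components have genus less than $g$. By (A2), (A4), and the minimality of $g$, the right-hand side vanishes. This is a contradiction.
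\end{proof}

\medskip

\subsection{The formula in terms of differential operators}

Let $\cH$ be Givental's space of $V$-valued Laurent series, with the symplectic form $\varpi(f,f')=\mathrm{Res}_{z=0}\,\eta(f(-z),f'(z))dz$ and the usual polarization $f=f_++f_-$. The involution $f(z)\mapsto\overline f(-z)$ preserves both. So the admissible series form a polarized symplectic direct summand $\cH^{\mathrm{adm}}$. Writing $f=b(z)e_+-b(-z)e_-$ identifies~$\cH^{\mathrm{adm}}$ with Givental's space of a point, and it identifies $z\cdot1$ with $b=z$.

\medskip

We quantize $\cH^{\mathrm{adm}}$ with the Planck constant $\hbar:=2\eps^2$. The operators act on functions of
$$
\bt(z)=\sum_{k\text{ odd}}t_kz^k+\sum_{k\text{ even}}2u_k\omega z^k,\qquad\bq:=\bt-z.
$$
Let $S(z)$ be defined by $\eta(Sv,w)=\eta(v,w)+\sum_{d\ge1}\bigl\langle\frac{v}{z-\psi},w\bigr\rangle^{\mbC}_{0,d}$, in terms of the complex invariants. For degree reasons $\overline{S(z)v}=S(-z)\overline v$. Thus $R$ and $S$ commute with the involution, and Givental's formulas~\cite{Giv01} restrict to $\cH^{\mathrm{adm}}$:
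$$
\widehat RF(\bq)=\bigl(e^{\frac\hbar2\p_\cV}F\bigr)(R^{-1}\bq),\qquad\widehat S^{-1}F(\bq)=e^{W(\bq,\bq)/2\hbar}F([S\bq]_+).
$$
Here $\p_\cV$ is the second order operator given by the projection of $\cV$ to admissible series in both factors, and $W$ is Givental's quadratic form. For an admissible $f$ put
$$
\widehat f:=\p_{f_+}-\hbar^{-1}\varpi(f_-,\bq).
$$

\medskip

Let $Z:=\sum_dQ^dZ^X_d$, where now a domain of arithmetic genus $g$ is counted with the weight~$\eps^{g-1}$. Let $\cA:=\sum_l\frac{1}{2^ll!}\int_{\cR_l}\eps^{g-1}\Theta_l(\bt(\psi)^{\otimes l})$ be the corresponding ancestor potential. Let $\tau^\KW$ be the Kontsevich--Witten tau-function in the variable $b$, with genus parameter $\hbar$. We write $\sim$ for equality up to a factor independent of $\bt$.

\medskip

\begin{proposition}\label{proposition:operator formula}
There are admissible series $N\in V[[z]]$ and $N'\in z^{-1}V[[z^{-1}]]$ such that
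$$
\cA\sim e^{\eps\widehat N}\,\widehat R\,\tau^\KW,\qquad Z\sim\widehat S^{-1}e^{\eps\widehat{N'}}\cA.
$$
\end{proposition}
\begin{proof}
By Lemma~\ref{lemma:comparison}, we may compute $\cA$ using $\Theta^N$. By (A1), all distributions of the marked points between the halves of a doublet contribute equally. So the logarithm of the potential of~$\Theta^0$ is one half of the potential of $\Omega^0$, that is, one half of the potential of $\Omega^{\mathrm{top}}$ at $\bt+T$. On admissible series the two idempotents contribute equally, and $\Omega^{\mathrm{top}}_{g,l}(e_+^{\otimes l})=2^{g-1}$. Hence the potential of $\Theta^0$ is $\tau^\KW$ evaluated at $\bt+T$.

\medskip

An additional marked pair with insertion $f(\psi)$ acts on a potential as twice the derivative along the admissible part of $f$. The maps $\iota$ and $\theta$ raise the genus by $2$ and by $1$. Therefore~\eqref{eq:ThetaR} applies $e^{\eps^2\p_\cV}$ and substitutes $R^{-1}\bt$, while~\eqref{eq:ThetaN} applies $e^{\eps\p_N}$. Since $R^{-1}\bt+T-z=R^{-1}\bq$, we obtain the first formula.

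\medskip

For the second formula we compare descendants and ancestors as in~\cite{KM98}. The contribution of the doublets to $\log Z$ is one half of the complex descendant potential. By~\cite{Giv01}, up to a constant it equals $W(\bq,\bq)/4\eps^2$ plus their contribution to $\log\cA$ at $[S\bq]_+=[S\bt]_+-z$.

\medskip

Consider next a connected domain with $g+l\ge2$. The difference between $\psi_i$ and the pull-back of $\psi_i$ from $\cR_{g,l}$ is the class of the locus where $x_i$ lies on a rational tail with no other marked points. This tail does not contain $\ox_i$, so it is a half of a doublet attached at a nonreal node. Properties (A3) and (A4) on the space of maps then give the same recursion as in~\cite{KM98}. Thus the descendant invariants at $\bt$ equal the ancestor invariants at $[S\bt]_+$.

\medskip

The remaining cases $(g,l)=(0,0),(1,0),(0,1)$ contribute constants and $\eps^{-1}$ times a linear function of $\bt$. The map $\bt\mapsto[S\bt]_+$ is invertible, so this function equals $-\frac12\varpi(N',[S\bt]_+)$ for some admissible $N'\in z^{-1}V[[z^{-1}]]$.
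\end{proof}

\medskip

\subsection{The constraints}

\begin{proposition}\label{proposition:line}
Theorem~\ref{theorem:main} holds for $\mbP^1$.
\end{proposition}
\begin{proof}
Put
$$
\ell_0:=z\p_z+\tfrac12+\mu+z^{-1}\,2\omega\cup,\qquad\ell_0^\star:=z\p_z+\tfrac12+\mu+z^{-1}\,2\omega\star,
$$
and let $\ell_k:=(\ell_0z)^k\ell_0$ and $\ell^\star_k:=(\ell^\star_0z)^k\ell^\star_0$. These operators are infinitesimally symplectic, and $S\ell_k=\ell^\star_kS$, see~\cite{Giv01}. For even $k$, which we assume from now on, they preserve $\cH^{\mathrm{adm}}$. We have
$$
\ell_kz^l=\frac{(l+k)!}{(l-1)!}\left(z^{l+k}+(H_{l+k}-H_{l-1})2\omega z^{l+k-1}\right)\ \ (l\ge1),\qquad\ell_k(\omega z^l)=\frac{(l+k+1)!}{l!}\omega z^{l+k}\ \ (l\ge0),
$$
and $\ell_k(-z)^{-1-b}=(a+1)!\,(b+1)!\,2\omega z^a$ for $a,b\ge0$ with $a+b=k-2$. Hence $-\widehat\ell_k$ is the operator~\eqref{eq:L} with $\chi=1$ and with the last sum multiplied by $\eps^2$. By~\eqref{eq:dimension}, it suffices to prove that $\widehat\ell_kZ=0$.

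\medskip

For $k=0$ the operator has order one, so we can apply it to each part of $\log Z$. For connected domains the equation follows from~\eqref{eq:dimension},~\eqref{eq:dilaton}, and~\eqref{eq:divisor}. For doublets it is the restriction of the complex $L_0$-constraint. Thus $\widehat\ell_0Z=0$.

\medskip

We call $F$ an eigenfunction of an operator $O$ if $F^{-1}OF$ does not depend on $\bt$. Conjugation by $\widehat R$ or $\widehat S$ agrees with conjugation by $R$ or $S$ up to additive constants~\cite{Giv01}. Moreover, for an infinitesimally symplectic $\ell$ we have $[\widehat\ell,\widehat f\,]=\widehat{\ell f}$, and so
\begin{equation}\label{eq:conjugation}
e^{\eps\widehat f}\,\widehat\ell\,e^{-\eps\widehat f}=\widehat\ell-\eps\,\widehat{\ell f}+\mathrm{const}.
\end{equation}
For $\ell=\ell_k^\star$ and $f=N$ or $f=N'$ the constant is a finite sum.

\medskip

By~\eqref{eq:R}, we have $R^{-1}\ell^\star_0R=z\p_z+\frac12+z^{-1}\,2\omega\star$. In the variable $b$ this is $z\p_z+\frac12+\frac2z$. So $R^{-1}\ell^\star_kR$ acts on $\cH^{\mathrm{adm}}$ as $\sum_{i=-1}^k\binom{k+1}{i+1}2^{k-i}\ell^{\mathrm{pt}}_i$, where the $\ell^{\mathrm{pt}}_i$ give the Virasoro operators of a point. By the Kontsevich--Witten theorem~\cite{Wit91,Kon92}, $\widehat R\,\tau^\KW$ is an eigenfunction of $\widehat{\ell^\star_k}$. Proposition~\ref{proposition:operator formula} and~\eqref{eq:conjugation} now give two statements:
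\begin{enumerate}[ (a)]
\item $\cA$ is an eigenfunction of $\widehat{\ell_k^\star}-\eps\,\widehat{\ell_k^\star N}$;
\item $Z$ is an eigenfunction of $\widehat\ell_k$ if and only if $\cA$ is an eigenfunction of $\widehat{\ell_k^\star}+\eps\,\widehat{\ell_k^\star N'}$.
\end{enumerate}

\medskip

Take $k=0$ and subtract. We see that $\cA$ is an eigenfunction of $\widehat f$, where $f:=\ell_0^\star(N+N')$. The coefficient of $\eps^{-2}$ shows that $\p_{f_+}\mathcal F_0-\varpi(f_-,\bq)$ is constant on admissible $\bt$, where $\mathcal F_0$ is the complex ancestor potential in genus $0$. Since $\mathcal F_0=O(\bt^3)$, we get $f_-=0$. If $f_nz^n$ were the lowest nonzero term of $f_+$, then at $\bt=x\omega$ we would have
$$
\p_{f_+}\mathcal F_0=\eta\bigl(\omega^{\star(n+2)},f_n\bigr)\frac{x^{n+2}}{(n+2)!}+O(x^{n+3}).
$$
The leading coefficient is nonzero because $f$ is admissible. Therefore $f=0$.

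\medskip

It follows that $\ell_k^\star N'=-\ell_k^\star N$ for all even $k$, so the operators in (a) and (b) coincide. Hence $\widehat\ell_kZ=c_kZ$ for some constants $c_k$. Finally, $[\widehat\ell_0,\widehat\ell_k]=k\widehat\ell_k$ and $\widehat\ell_0Z=0$ give $c_k=0$.
\end{proof}

\medskip

\section{Connected sums}\label{section:sums}

In this section we compute the stationary invariants and show that the constraints pass through a connected sum in both directions. We will often write a curve $X_1$ as its connected sum with the doublet $\mbP^1\sqcup\mbP^1$, which we call the \emph{cap}.

\medskip

\subsection{The stationary sector}

\begin{lemma}\label{lemma:stationary}
Let $X$ be connected of genus $h$. Put $w_\lambda:=(\epsilon_\lambda\dim\lambda/d!)^{1-h}$ if $\lambda=\lambda'$, and $w_\lambda:=0$ otherwise. Then
$$
Z^X_d(0,u,0)\doteq\sum_{\lambda\vdash d}w_\lambda E_\lambda(u),\qquad Z^X_\lambda(0,u,0)\doteq\frac{d!}{\dim\lambda}\,w_\lambda E_\lambda(u).
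$$
\end{lemma}
\begin{proof}
Apply~\eqref{eq:degeneration} and (C1) to the sum of $X$ and the cap. Setting $u'=0$ gives the first formula with some coefficients $w^X_\lambda$. For general $u'$, the linear independence of the $E_\lambda(u'')$ gives the second formula with the same coefficients. By~\eqref{eq:degeneration},
$$
w_\lambda^{X_1\#X_2}\doteq w^{X_1}_\lambda w^{X_2}_\lambda\,(\dim\lambda/d!)^{-2},
$$
where for a doublet we put $w_\lambda^{X_2}:=(\dim\lambda/d!)^{\chi(C)}$. The quotients of the two real projective lines are the disc and $\mbR\mbP^2$. By the classification of surfaces, $X$ is a connected sum of $m\ge1$ real projective lines and a doublet with halves of genus $g'$, where $h=2g'+m-1$. Now (B3) gives $w^X_\lambda\doteq w_\lambda$.
\end{proof}

\medskip

\begin{lemma}\label{lemma:uniqueness}
A series annihilated by all $L_k$ and $D_n(\gamma)$ is determined by its restriction to $t=s=0$. A series in $t,u$ annihilated by all $L_k$ is determined by its restriction to $t=0$.
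\end{lemma}
\begin{proof}
Modulo terms that do not lower the total degree in $t$ and $s$, we have $L_k=-(k+1)!\frac{\p}{\p t_{k+1}}$ and $D_n(\gamma_\alpha)=-n!\frac{\p}{\p s^\alpha_n}$. The lemma follows by induction on this degree.
\end{proof}

\medskip

\subsection{Gluing and cancellation}

Let $W\subset H^1(X)$ be a $\phi^*$-invariant subspace. We say that \emph{the constraints hold for $(X,W)$} if the equations of Theorem~\ref{theorem:main} hold, for all real orientations and all degrees, when $\gamma$ and all $s_k$ lie in $W$.

\medskip

\begin{proposition}\label{proposition:sum}
Let $X=X_1\#X_2$, with neck $c$. Suppose that $X_1$ is connected, and that $X_2$ is either a doublet or a connected curve for which Theorem~\ref{theorem:main} holds.
\begin{enumerate}[ 1.]
\item If Theorem~\ref{theorem:main} holds for $X_1$, then the constraints hold for $(X,W_c)$.

\smallskip

\item Suppose that $X_2$ is connected and that the constraints hold for $(X,W)$, where $W\subset W_c$ maps onto $H^1(X_1)$. Then Theorem~\ref{theorem:main} holds for $X_1$.
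\end{enumerate}
\end{proposition}
\begin{proof}
Let $O$ be $L_k$ or $D_n(\gamma)$ with $\gamma\in W_c$. Let $O_1,O_2$ be the corresponding operators for the two pairs. We claim that, for $s_k\in W_c$,
\begin{equation}\label{eq:Leibniz}
(OZ^X_d)(t,u'+u'',s)=\sum_{\lambda\vdash d}\left((O_1Z^{X_1}_\lambda)\,Z^{X_2}_\lambda+Z^{X_1}_\lambda\,(O_2Z^{X_2}_\lambda)\right).
\end{equation}
For the terms of $O$ with derivatives in $t$ or $s$, this is the Leibniz rule applied to~\eqref{eq:degeneration}. In the other terms, each derivative in $u$ may be replaced by the derivative in $u'$ or by the derivative in $u''$. So it suffices that the coefficients of these terms are additive. We have $u=u'+u''$ and $\chi=\chi_1+\chi_2$. For odd $l+n$ the product $\gamma s_l$ is anti-invariant, so the two halves of a doublet contribute equally to its integral, and $(\gamma,s_l)=(\gamma',s'_l)+(\gamma'',s''_l)$. For even $l+n$ the coefficient is irrelevant, because $\frac{\p}{\p u_{l+n-1}}$ annihilates $Z^X_d$. This proves~\eqref{eq:Leibniz}.

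\medskip

Suppose that, for some $d$, the series $O_1Z^{X_1}_\lambda$ are not all zero. Let $m$ be the lowest total degree in $t,s$ that occurs in them, and let $F_\lambda$ be their parts of degree $m$. Apply~\eqref{eq:Leibniz} to the sum of $X_1$ and the cap. By (C1) and (C2), the part of degree $m$ in $(OZ^{X_1}_d)(t,u'+u'',s)$ equals, up to sign,
$$
\sum_{\lambda\vdash d}F_\lambda(t,u',s)\,\frac{\dim\lambda}{d!}\,E_\lambda(u'').
$$
This has two consequences. First, the sum is nonzero. So if Theorem~\ref{theorem:main} holds for a connected curve, then its relative potentials satisfy the constraints; the converse is immediate from~\eqref{eq:Leibniz}. Second, the sum does not depend on the $u''_k$ with odd $k$. Hence
\begin{equation}\label{eq:support}
F_\lambda=0\quad\text{unless }\lambda=\lambda'.
\end{equation}

\medskip

By the first consequence and (C2), we have $O_2Z^{X_2}_\lambda=0$ under our assumptions. Part 1 now follows from~\eqref{eq:Leibniz}.

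\medskip

For Part 2, suppose again that some $F_\lambda$ is nonzero. If $O_1=D_n(\gamma')$, lift $\gamma'$ to an eigenvector $\gamma\in W$. Take the part of degree $m$ in~\eqref{eq:Leibniz} with $s_k\in W$. We get
$$
\sum_{\lambda\vdash d}F_\lambda(t,u',s')\,Z^{X_2}_\lambda(0,u'',0)=0.
$$
By Lemma~\ref{lemma:stationary}, the series $Z^{X_2}_\lambda(0,u'',0)$ with $\lambda=\lambda'$ are linearly independent. Since $W$ maps onto~$H^1(X_1)$, this and~\eqref{eq:support} force all $F_\lambda$ to vanish, which is a contradiction. So the relative potentials of $X_1$ satisfy the constraints, and hence so does $Z^{X_1}_d$.
\end{proof}

\medskip

\section{Proof of Theorem~\ref{theorem:main}}\label{section:proof}

Up to deformation, a real curve is determined by the surface $X/\phi$. Any decomposition of this surface as a connected sum gives a decomposition of $X$. We use these facts without further comment.

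\medskip

\subsection{Curves without ovals}\label{subsection:no ovals}

Let $X_0$ be the projective line without real points, so that its quotient is $\mbR\mbP^2$. Let $X$ be a connected curve of genus $h$ without ovals. Its quotient is a connected sum of $h+1$ copies of $\mbR\mbP^2$.

\medskip

If $h$ is even, then $X$ is the sum of $X_0$ and a doublet. Each circle of the neck separates $X$, so $W_c=H^1(X)$. The theorem follows from Proposition~\ref{proposition:line} and Part 1 of Proposition~\ref{proposition:sum}.

\medskip

If $h$ is odd, then $X\#X_0$ has even genus and no ovals, so the theorem holds for it. Part 2 of Proposition~\ref{proposition:sum}, with $W=W_c$, gives the theorem for $X$.

\medskip

\subsection{The elliptic curve with one oval}\label{subsection:elliptic}

Let $K$ and $M$ be the real elliptic curves whose quotients are the Klein bottle and the M\"obius band. We already know the theorem for $K$. On both curves, $H^1$ has a basis $\gamma_+,\gamma_-$ with $\overline\gamma_\pm=\pm\gamma_\pm$ and $\int\gamma_+\gamma_-=1$. We use these bases to identify $H^*(K)$ with~$H^*(M)$. The following lemma proves the theorem for $M$.

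\medskip

\begin{lemma}\label{lemma:elliptic}
We have $Z^M_d\doteq Z^K_d$.
\end{lemma}
\begin{proof}
The complex Gromov--Witten classes of an elliptic curve are deformation invariant, and hence invariant under $\mathrm{SL}_2(\mbC)$. So the doublets contribute equally for $K$ and $M$.

\medskip

Both curves are sums of two real projective lines. By Propositions~\ref{proposition:line} and~\ref{proposition:sum}, both potentials satisfy the constraints $L_k$ at $s=0$. By Lemmas~\ref{lemma:stationary} and~\ref{lemma:uniqueness}, they agree at $s=0$ up to $(\pm1)^d$. The substitution $Q\mapsto-Q$ preserves (A1)--(A4), so we may assume that the sign is $+$. Taking logarithms, we see that the connected invariants without odd insertions agree.

\medskip

Call a class on $\oM_{g,n}$ \emph{basic} if it is the push-forward of a monomial in the $\psi$-classes under the gluing map of a stable graph, possibly the trivial one. The pull-back of a basic class under a gluing map is a linear combination of products of basic classes. We prove that the numbers $\langle a;v\rangle_{g,l}$ of $K$ and $M$ agree for all basic $a$, by induction on $(g,l)$ in the lexicographic order. This is enough: an elliptic curve contains no rational curves, so descendants coincide with ancestors.

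\medskip

In genus $0$ all maps are constant and the numbers vanish. Let $g\ge1$. If the graph of $a$ has an edge, then~\eqref{eq:splitting} expresses $\langle a;v\rangle_{g,l}$ through contributions of doublets and through numbers with smaller $(g,l)$ and basic classes. The expression is the same for $K$ and $M$, so the induction hypothesis applies.

\medskip

It remains to consider a monomial $a$ in the $\psi$-classes. If there are no odd insertions, we have already shown that the numbers agree. Otherwise, by~\eqref{eq:dimension}, both numbers vanish unless there are at least two odd insertions and the degree of the monomial is
$$
g-1+\sum_{i=1}^l\left(1-\tfrac12\deg v_i\right)\ge g.
$$
By the theorem of Clader, Janda, Wang, and Zakharov~\cite{CJWZ23}, every monomial of degree $g$ in the $\psi$-classes on $\oM_{g,n}$ is a sum of tautological boundary classes without $\kappa$-classes. In our terms, it is a linear combination of basic classes whose graphs have at least one edge. Multiplying by $\psi$-classes, we get the same in higher degrees. This reduces the claim to the previous case.
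\end{proof}

\medskip

\subsection{Removing an oval}

We finish the proof by induction on the number of ovals, starting from Section~\ref{subsection:no ovals}. Let $X$ be connected with an oval $o$, and consider $\widetilde X:=X\#K$, with neck $c$.

\medskip

The Klein bottle summand of $\widetilde X/\phi$ contains two disjoint M\"obius bands. Let $m$ be the core of the first one. Join $m$ to $o$ by an arc that avoids the second band. A regular neighbourhood of the union of $o$, $m$, and the arc is bounded by $o$ and one more circle $\widetilde c$. Capping off $\widetilde c$ turns this neighbourhood into a M\"obius band with boundary $o$. We obtain a second decomposition
$$
\widetilde X=X'\#M,
$$
whose neck lies over $\widetilde c$. The curve $X'$ has one oval fewer than $X$. It is connected, because its quotient contains the second band. By the induction hypothesis, Section~\ref{subsection:elliptic}, and Part 1 of Proposition~\ref{proposition:sum}, the constraints hold for $(\widetilde X,W_{\widetilde c})$. In particular, they hold for $W:=W_c\cap W_{\widetilde c}$.

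\medskip

We claim that $W$ maps onto $H^1(X)$. Let $\gamma\in H^1(X)$ be an eigenvector of $\phi^*$, and lift it to an eigenvector in $W_c$.

\medskip

Suppose that $\gamma$ is anti-invariant. The two circles of any neck bound an invariant subsurface, whose orientation is reversed by $\phi$. So the homology class of each of them is $\phi_*$-invariant, and every anti-invariant class vanishes on it. Thus the lift lies in $W$.

\medskip

Suppose that $\gamma$ is invariant, so that the lift is a class on $\widetilde X/\phi$. In the homology of this surface we have $[\widetilde c\,]=\pm[o]\pm2[m]$. Let $\kappa$ be the pull-back of a nonzero class in the first cohomology of the Klein bottle, under the map collapsing the summand $X/\phi$. Then $\kappa$ lies in $W_c$ and maps to zero in $H^1(X)$. It vanishes on $o$ but not on $m$, so it does not vanish on $\widetilde c$. Adding a multiple of~$\kappa$, we can move the lift into $W$. This proves the claim.

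\medskip

Part 2 of Proposition~\ref{proposition:sum}, applied to $\widetilde X=X\#K$, now gives Theorem~\ref{theorem:main} for $X$.\qed

\medskip

\section{The solution of the constraints and examples}\label{section:solution}

In this section we prove Theorem~\ref{theorem:formula} and write out two special cases.

\medskip

\subsection{Proof of Theorem~\ref{theorem:formula}}

At $t=s=0$ we have $\varphi=y$ and $A(x)=-x$, so $\exp(G_\lambda)=E_\lambda(u)$. By Theorem~\ref{theorem:main} and Lemmas~\ref{lemma:stationary} and~\ref{lemma:uniqueness}, it suffices to check that each $\exp(G_\lambda)$ satisfies the constraints. The series $G_\lambda$ is affine in $u$, with
\begin{equation}\label{eq:u-derivative}
\frac{\p G_\lambda}{\p u_a}=\frac{\Tr_\lambda\varphi^{a+1}}{(a+1)!}.
\end{equation}

\medskip

Let $\cX_k$ be the derivation obtained by setting $\chi=0$ in~\eqref{eq:L}. Then
$$
\cX_kY=x^{k+1}Y',\qquad\cX_kU=x^{k+1}U',\qquad\cX_kB=(x^{k+1}B)'.
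$$
Hence $\cX_k\varphi=-\varphi^{k+1}$, and $\cX_k$ annihilates $U(\varphi)$ and $B(\varphi)\varphi'$. Using $y=-\sum_lq_l\varphi^l/l!$, we also find
\begin{gather*}
\cX_k\left(A(\varphi)+y\log\frac\varphi y\right)=\sum_{l\text{ odd}}\frac{q_l}{(l-1)!}(H_{l+k}-H_{l-1})\varphi^{l+k},\\
\cX_k\log\frac{\varphi(y_1)-\varphi(y_2)}{y_1-y_2}=-\sum_{i=0}^k\varphi(y_1)^i\varphi(y_2)^{k-i}.
\end{gather*}
Since $\Tr_\lambda1=0$, it follows that
$$
\cX_kG_\lambda=-\chi\sum_{l\text{ odd}}\frac{q_l}{(l-1)!}(H_{l+k}-H_{l-1})\Tr_\lambda\varphi^{l+k}-\frac\chi2\sum_{i=1}^{k-1}\Tr_\lambda\varphi^i\,\Tr_\lambda\varphi^{k-i}.
$$
By~\eqref{eq:u-derivative}, this cancels the contribution of the terms of~\eqref{eq:L} that contain $\chi$. So $L_k\exp(G_\lambda)=0$.

\medskip

Put $s(x):=\sum_ls_lx^l/l!$. The first sum in~\eqref{eq:D} sends $B(x)$ to $-x^nY'(x)(\gamma_\alpha,s(x))$. Since $Y'(\varphi)\varphi'=1$, it sends $G_\lambda$ to $-\Tr_\lambda\left[\varphi^n(\gamma_\alpha,s(\varphi))\right]$. By~\eqref{eq:u-derivative}, the second sum gives the opposite value. So $D_n(\gamma_\alpha)\exp(G_\lambda)=0$.\qed

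\medskip

\subsection{Odd insertions}

Suppose that the sign in Theorem~\ref{theorem:formula} is $+$, and let $w_\lambda$ be as in Lemma~\ref{lemma:stationary}. For $v_1,\ldots,v_{2m}\in H^1(X)$ with $\overline v_i=(-1)^{k_i+1}v_i$, setting $t=u=0$ gives
$$
\langle\tau_{k_1}(v_1)\cdots\tau_{k_{2m}}(v_{2m})\rangle^\bullet_d=\sum_{\lambda\vdash d}w_\lambda\,\mathrm{Pf}\left(\frac{2\,\bp_{k_i+k_j}(\lambda)}{k_i!\,k_j!}\int_Xv_iv_j\right)_{1\le i,j\le2m},
$$
where $\bp_0:=0$.

\medskip

\subsection{A descendant of the unit}

With the same sign, the coefficient of $t_3$ gives
$$
\langle\tau_3(1)\rangle^\bullet_d=(1-h)\sum_{\lambda\vdash d}w_\lambda\left(\frac{\bp_1(\lambda)^2}{6}-\frac{11\,\bp_3(\lambda)}{18}\right).
$$
Let $X=\mbP^1$, so that $\sum_\lambda w_\lambda Q^{|\lambda|}=e^{Q-Q^2/2}$. Dividing by this series and taking the coefficient of $Q^3$, we obtain the connected invariants
$$
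\langle\tau_2(\omega)\rangle_{0,3}=-\frac13,\qquad\langle\tau_3(1)\rangle_{0,3}=\frac89.
$$
These values can be checked independently. Here $\langle\tau_0(\omega)\tau_0(\omega)\rangle_{0,1}=1$, and the comparison of descendants with ancestors on $\cR_{0,2}$ gives $\langle\tau_0(\omega)\tau_2(\omega)\rangle_{0,3}=-1$ and $\langle\tau_0(\omega)\tau_3(1)\rangle_{0,3}=2$. The divisor equation~\eqref{eq:divisor} then returns the same two values.

\medskip

\appendix

\section{Technical lemmas}

\begin{lemma}\label{lemma:boundary}
In the notation of~\eqref{eq:splitting}, we have $j^*\xi_*b=\iota_*j_{\mathcal B}^*b$ for all $b\in H^*(\mathcal B)$.
\end{lemma}
\begin{proof}
The fibre product of $j$ and $\xi$ parametrizes real curves with a chosen branch at a node of the type prescribed by $\mathcal B$. It is the disjoint union of the loci where this node is nonreal and where it is real.

\medskip

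In the first case, let $\zeta,\zeta'$ be smoothing parameters of the node and of its conjugate. In these coordinates the real locus is $\zeta'=\overline\zeta$, which is transverse to $\zeta=0$. This part of the fibre product is~$\cR_{\mathcal B}$, and it contributes $\iota_*j_{\mathcal B}^*b$.

\medskip

In the second case the real locus is $\zeta\in\mbR$. The intersection with $\zeta=0$ is clean, and the excess bundle has real rank one. Its Euler class is $2$-torsion, so this part contributes zero.
\end{proof}

\medskip

The next lemma is an elementary cohomological form of the nilpotence of algebraically trivial cycles, due to Voevodsky and Voisin~\cite{Voe95,Voi96}.

\begin{lemma}\label{lemma:nilpotence}
Let $g\ge1$, $m>6g-2$, and $n\ge m+2$. For $3\le i\le m+2$, let $P_i\in H^2(\oM_{g,n})$ be the pull-back of $\Delta_{13}-\Delta_{23}\in H^2(\oM_{g,3})$ under the map remembering the points $1,2,i$. Then $\prod_iP_i$ is a sum of classes $\xi_*b$, where $\xi$ runs through the gluing maps of the divisors lying over the boundary of $\oM_{g,2}$.
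\end{lemma}
\begin{proof}
Let $\mathcal U\subset\oM_{g,n}$ be the preimage of $\mathcal M_{g,2}$. On $\mathcal U$ the product is pulled back from the $m$-th fibre power of the universal curve over $\mathcal M_{g,2}$. Each factor vanishes on the fibres, since two points of a connected curve are homologous. So each factor lies in the first step of the Leray filtration, and the product lies in the $m$-th step. This step is zero because $m>\dim_\mbR\mathcal M_{g,2}$. By Deligne's theorem~\cite[Corollaire~8.2.8]{Del74}, a class vanishing on $\mathcal U$ is a push-forward from a resolution of the complement of $\mathcal U$, which the gluing maps provide.
\end{proof}

\end{document}
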